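\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\noindent{\LARGE\bf Bose-Einstein Condensation of the relativistic charged scalar field beyond perturbation theory.\par}
\medskip
\noindent{\Large\bf Long range order and the Goldstone mode on the lattice.\par}
\bigskip
\noindent{\small Claude. Autonomous unpublished manuscript}
\bigskip

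{\small\noindent{\bf Abstract}
We prove Bose-Einstein condensation in the thermodynamic limit for the complex scalar field with mass $m$, chemical potential $\mu$ and interaction $\la|\ph|^4$, on a spatial lattice and in continuous time. The result holds at zero and positive temperature $T$ in three or more space dimensions, and for the ground state in two. It covers every $\mu>m$ at weak coupling and every coupling at large $\mu$. In these regimes the two-point function is close to $(\mu^2-m^2)/\la$ at all distances, the $U(1)$ symmetry is spontaneously broken, and there is a Goldstone mode. For $\mu<m$ there is no condensate. The complex Euclidean action is controlled by a correlation inequality, valid for every lattice spacing, according to which a chemical potential can only strengthen the correlations. The ultraviolet cutoff is not removed at fixed coupling.\par}

\section{Introduction}

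The subject of this paper is the existence of a Bose-Einstein condensate for an interacting relativistic charged field, without any expansion in the coupling constant.

The expected picture goes back to Kapusta \cite{Ka81} and to Haber and Weldon \cite{HW82}. A chemical potential $\mu$ replaces $m^2$ by $m^2-\mu^2$ in the classical potential. For $\mu>m$ the minima therefore lie on the circle
\begin{equation}\label{eq:W}
|\ph|^2=W,\qquad W\doteq\frac{\mu^2-m^2}{\la}.
\end{equation}
At low temperature the quantum field should choose a point of this circle, although its vacuum is massive and symmetric. The same mechanism is invoked for meson condensation in dense matter.

Brunetti, Fredenhagen and Pinamonti \cite{BFP21} constructed equilibrium states over the background \eqref{eq:W} as formal power series, building on \cite{FL14,DHP17}. They argued that the rescaled field $\sqrt\la\,\ph$ should become classical as $\la\to0$, a relativistic counterpart of the Gross-Pitaevskii limit. In their expansion the Goldstone mode belongs to the full series and is absent from its truncations. Such a construction takes the condensate as an input, and it cannot decide whether the true equilibrium state has one. The relation between finite density and symmetry breaking beyond perturbation theory is also raised as an open question in \cite{NPS23}.

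The standard tool for proving that a continuous symmetry is broken is reflection positivity \cite{FSS76,DLS78}. It applies to the neutral field with a sufficiently negative mass term and to quantum rotors \cite{DLP79,WPS15}, and to hard-core lattice bosons at half filling \cite{ALSSY04}. A chemical potential makes the Euclidean action complex and destroys reflection positivity in space. For this reason the lattice version of the model has become a test case for numerical approaches to the sign problem, and condensation is clearly seen in simulations \cite{Aa09,GK13}. For non relativistic particles, algebraic constructions are given in \cite{GP25,GP26}, and proofs of condensation in the dilute hard-sphere gas have recently been announced in \cite{OA26a,OA26b}. The latter rest on the positive measure on the trajectories of a fixed number of particles. They do not cover a field whose interaction creates and annihilates pairs. We are not aware of an earlier proof that a chemical potential produces a condensate in an interacting relativistic field in infinite volume, with or without a cutoff.

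We shall give such a proof for the Hamiltonian theory on a spatial lattice of arbitrary spacing. Our main result, Theorem \ref{th:main}, reads as follows in lattice units. Let $\mu^2-m^2$ be bounded below by any positive constant and let $W$ be large compared with $1+T$. Then the exact Gibbs state $\om$ satisfies
\[
(1-\epsilon)W\le\om(\overline\ph_x\ph_y)\le(1+\epsilon)W
\]
for all sites $x,y$, uniformly in the volume, with $\epsilon\to0$ as $(1+T)/W\to0$. This holds in space dimension $d\ge3$, and for the ground state in $d=2$. There is thus a condensate for every $\mu>m$ and every temperature when $\la$ is small, and for every $\la$ when $\mu$ is large. The first case establishes, on the lattice, the classical limit expected in \cite{BFP21}. We also show that there is no condensate for $\mu<m$, so that $\mu=m$ is the exact threshold in the weak coupling limit. Finally we obtain a non vanishing one-point function and a Goldstone mode whose frequency vanishes at least linearly with the momentum.

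The proof has three ingredients. The first is a correlation inequality. When the modulus of the field is held fixed, its phase is an $XY$ model in an imaginary vector potential, and we show that this potential can only increase the correlations. This removes the sign problem. The argument combines the duplicated angles of Ginibre \cite{Gi70} with a use of the Cauchy-Schwarz inequality modelled on that of Regev and Stephens-Davidowitz \cite{RS17} for Gaussian weights. The second ingredient shows that the chemical potential keeps the modulus large outside a sparse region of spacetime. We derive this from the stability of equilibrium states, expressed through double commutators in the spirit of \cite{Wa66}. The third is a lower bound on $XY$ correlations by a second moment over random paths. Averages over paths which rarely meet come from \cite{BPP98,HM98} and were applied to spin systems in \cite{AMMSS18,GS22}; see \cite{DG23} for independent random couplings. A second moment over random routes, with detours around unusable regions, is also central to \cite{OA26a}. We prove the version needed here in full.

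Two limitations should be stated. We do not remove the lattice at fixed $\la$. In four spacetime dimensions the interaction is not expected to survive that limit (for a real field see \cite{AD21}), whereas in three the problem is meaningful and remains open. Moreover, our statements are bounds on finite volume Gibbs states, uniform in the volume. We do not construct the dynamics of the infinite system.

Section \ref{se:states} introduces the model and proves the two inequalities for the phase. Section \ref{se:density} treats the modulus and constructs the condensate. Symmetry breaking and the Goldstone mode are the subject of Section \ref{se:ssb}. Two technical propositions are proved in the appendices.

\section{Equilibrium states for the charged field on a lattice}\label{se:states}

In this section we define the equilibrium states and separate the modulus of the field from its phase. Nothing here requires a restriction on the size of the parameters.

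\subsection{The Hamiltonian and its Gibbs states}

Let $\La=(\ZZ/L\ZZ)^d$, with $d\ge2$ and $L\ge3$. Each site carries a complex variable $\ph_x=r_xe^{i\theta_x}$, regarded also as a vector $(\ph_{x,1},\ph_{x,2})\in\RR^2$, and a momentum $\pi_x=-i\nabla_{\ph_x}$. A dot denotes the scalar product of $\RR^2$, and $\ph_x^\perp\doteq(-\ph_{x,2},\ph_{x,1})$. The Hamiltonian and the charge act on $L^2(\mathbb C^\La)$ as
\[
H\doteq\sum_x\Big(\frac12|\pi_x|^2+\frac{m^2}2r_x^2+\frac\la4r_x^4\Big)+\frac12\sum_{\langle xy\rangle}|\ph_x-\ph_y|^2,
\qquad Q\doteq\sum_xq_x,
\]
where $q_x\doteq\ph_x^\perp\cdot\pi_x=-i\partial/\partial\theta_x$ and $\langle xy\rangle$ runs over unordered pairs of neighbours. We take $m,\la>0$ and, by charge conjugation, $\mu>0$. The lattice spacing has been set to one. The theory with spacing $a$ is brought to this form by using $am$, $a\mu$, $aT$, $a^{3-d}\la$ and $a^{(d-1)/2}\ph$ in place of $m$, $\mu$, $T$, $\la$ and $\ph$.

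With $\sigma\doteq\mu^2-m^2$ and $\Pi_x\doteq\pi_x-\mu\ph_x^\perp$ we have
\begin{equation}\label{eq:K}
K\doteq H-\mu Q=\frac12\sum_x|\Pi_x|^2+V,\qquad
V\doteq\frac12\sum_{\langle xy\rangle}|\ph_x-\ph_y|^2+\sum_x\Big(\frac\la4r_x^4-\frac\sigma2r_x^2\Big).
\end{equation}
This is a Schr\"odinger operator with constant magnetic field and confining quartic potential. It is essentially selfadjoint on Schwartz space, $e^{-\beta K}$ is of trace class, and every polynomial in $\ph$ and $\pi$ is bounded relative to a power of $K$. These standard facts justify the manipulations with traces below. The equilibrium state at temperature $T=1/\beta$ is
\[
\om(O)=\om_{\beta,\mu}(O)\doteq Z^{-1}\Tr\big(e^{-\beta K}O\big),\qquad Z\doteq\Tr e^{-\beta K}.
\]
By the ground state we mean the limit $\beta\to\infty$ at fixed $L$. The bounds in our theorems are uniform for large $\beta$ and pass to this limit.

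Let $E_i$ be the eigenvalues of $K$ and $\rho_i=e^{-\beta E_i}/Z$. For every polynomial $O$,
\begin{equation}\label{eq:D}
\mathcal D(O)\doteq\om([O^*,[K,O]])=\sum_{i,j}(\rho_i-\rho_j)(E_j-E_i)|O_{ji}|^2\ge0 .
\end{equation}

\subsection{Functional integral and the law of the modulus}\label{se:integral}

By the Feynman-Kac-It\^o formula \cite[Section 15]{Si05}, Euclidean expectations are given by the complex measure
\[
\nu(d\ph)\doteq Z^{-1}\exp\Big(-i\mu\sum_x\int_0^\beta\ph_x^\perp\cdot d\ph_x-\int_0^\beta V(\ph(t))\,dt\Big)\mathcal W(d\ph),
\]
where $\mathcal W$ is the Wiener measure on loops of period $\beta$ in $\mathbb C^\La$. Let $\delta=\beta/N$ with $N\geq3$. We define $\nu_N$ by replacing $\int V$ with $\delta\sum_kV(\ph(k\delta))$ and normalizing. Jensen's inequality bounds $e^{-\delta\sum_kV(\ph(k\delta))}$ by the mean of the $e^{-\beta V(\ph(k\delta))}$, which gives uniform integrability. Hence, at fixed $L$ and $\beta$, $\nu_N\to\nu$ in total variation, also after multiplication by a polynomial in the fields. The same estimate gives
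\begin{equation}\label{eq:dia}
\Tr e^{-\beta K}\le(2\pi\beta)^{-|\La|}\int e^{-\beta V(\ph)}d\ph .
\end{equation}

On one site $\frac12|\Pi|^2=\frac12(|\pi|^2+\mu^2r^2)-\mu q$. So the kernel of $e^{-\delta|\Pi|^2/2}$ is Mehler's kernel, rotated by an imaginary angle:
\begin{equation}\label{eq:mehler}
\frac{\mu}{2\pi\sinh\mu\delta}\exp\Big(-\frac\mu2(r^2+r'^2)\coth\mu\delta+\frac{\mu rr'}{\sinh\mu\delta}\cos(\theta-\theta'-i\mu\delta)\Big).
\end{equation}
The marginal of $\nu_N$ on the periodic grid $\La\times(\delta\ZZ/\beta\ZZ)$ is therefore proportional to
\[
\prod_e\exp\big(J_e\cos(\nabla_e\theta-iA_e)\big)\prod_vf(r_v)\,dr_v\,d\theta_v ,
\]
with a positive function $f$. Here $e=(v,v')$ runs over the edges, each with a fixed orientation, $\nabla_e\theta=\theta_v-\theta_{v'}$, and
\begin{equation}\label{eq:J}
J_e=\delta r_vr_{v'},\ A_e=0\ \text{ (spatial edges)},\qquad
J_e=\frac{\mu r_vr_{v'}}{\sinh\mu\delta},\ |A_e|=\mu\delta\ \text{ (temporal edges)}.
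\end{equation}

For any finite graph with couplings $J_e>0$ and real $A_e$, and for an integer valued function $s$ on the vertices, we set
\[
Z_A(s)\doteq\int e^{-is\cdot\theta}\prod_e\exp\big(J_e\cos(\nabla_e\theta-iA_e)\big)\prod_v\frac{d\theta_v}{2\pi},
\qquad G_A(s)\doteq\frac{Z_A(s)}{Z_A(0)} .
\]
A current $n$ assigns a non negative integer to each of the two directions of every edge, and $\partial n$ is its outflow minus its inflow. Expanding the exponentials gives the well known flux representation (see e.g. \cite{GK13})
\begin{equation}\label{eq:flux}
Z_A(s)=\sum_{\partial n=s}\ \prod_{\text{directed }e}\frac{(J_ee^{A_e}/2)^{n_e}}{n_e!}\ge0,
\end{equation}
where $A_e$ changes sign with the direction. For $A=0$ we have the ordinary $XY$ model, and $0\le G_0(s)=G_0(-s)\le1$.

We draw three consequences from \eqref{eq:flux}. First, the moduli on the grid are distributed according to a probability measure,
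\[
\PP_N(dr)\propto Z_A(0)\prod_vf(r_v)\,dr_v .
\]
In the limit, the image of $\nu$ under $\ph\mapsto r$ is a probability measure $\PP$ on continuous loops. Second, the $\nu$-expectation of any product of fields $\ph_x(t)$, $\overline\ph_y(t')$ is non negative. In particular $\om(\overline\ph_x\ph_y)$ is real and equals $\om(\ph_x\cdot\ph_y)$. Third, identifying $x$ with the vertex $(x,0)$ and putting $s=\one_x-\one_y$,
\begin{equation}\label{eq:twopoint}
\om(\overline\ph_x\ph_y)=\lim_{N\to\infty}\EE_N\Big[r_xr_y\,\frac{G_A(s)+G_A(-s)}2\Big].
\end{equation}
All of this remains true if $m^2$ is any real number, or depends on the site.

\subsection{The chemical potential strengthens the correlations}

A real vector potential weakens the correlations of the $XY$ model. An imaginary one has the opposite effect.

\begin{proposition}\label{pr:para}
On every finite graph, for all real $A$ and all $s$,
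\[
G_A(s)\,G_A(-s)\ge G_0(s)^2 .
\]
\end{proposition}
\begin{proof}
In the product $Z_A(s)Z_0(s')$ write the two sets of angles as $\theta=\alpha+\alpha'$ and $\theta'=\alpha-\alpha'$. The map $(\alpha,\alpha')\mapsto(\theta,\theta')$ is a surjective homomorphism of tori, so it preserves the Haar measure. Moreover
\[
\cos(\nabla_e\theta-iA_e)+\cos\nabla_e\theta'=2\cos(\nabla_e\alpha-iA_e/2)\cos(\nabla_e\alpha'-iA_e/2).
\]
Expanding the exponential on each edge we obtain
\[
Z_A(s)Z_0(s')=\sum_kc_k\,B_k(s+s')B_k(s-s'),\qquad c_k\doteq\prod_e\frac{(2J_e)^{k_e}}{k_e!},
\]
where $k$ runs over non negative integer functions on the edges and
\[
B_k(s)\doteq\int e^{-is\cdot\alpha}\prod_e\cos^{k_e}(\nabla_e\alpha-iA_e/2)\prod_v\frac{d\alpha_v}{2\pi}.
\]
Each cosine has real Fourier coefficients, hence $B_k(s)$ is real. As special cases,
\[
Z_A(0)Z_0(s)=\sum_kc_kB_k(s)B_k(-s),\qquad Z_A(\pm s)Z_0(0)=\sum_kc_kB_k(\pm s)^2 .
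\]
The Cauchy-Schwarz inequality concludes the proof.
\end{proof}

Together with \eqref{eq:twopoint} and the inequality between arithmetic and geometric means, this gives the bound on which the paper rests:
\begin{equation}\label{eq:reduction}
\om(\overline\ph_x\ph_y)\ge\limsup_{N\to\infty}\EE_N\big[r_xr_y\,G_0(\one_x-\one_y)\big].
\end{equation}
The right hand side involves an ordinary ferromagnet with random couplings. The following consequence is not needed later, but it is independent of the cutoff.

\begin{theorem}\label{th:para}
For all $m^2\in\RR$, all $\la,\mu,\beta>0$ and all $x,y\in\La$,
\[
\om_{\beta,\mu}(\overline\ph_x\ph_y)\ge\om_{\beta,0}(\overline\ph_x\ph_y).
\]
\end{theorem}
\begin{proof}
Let $\PP_N^0$ be defined as $\PP_N$, with the same $f$ and $J$ but with $A=0$. This amounts to dropping the rotation in \eqref{eq:mehler}. Since $\frac12\sum_x(|\pi_x|^2+\mu^2r_x^2)+V=H$, we have $\EE_N^0[r_xr_yG_0(\one_x-\one_y)]\to\om_{\beta,0}(\overline\ph_x\ph_y)$.

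The density of $\PP_N$ with respect to $\PP_N^0$ is proportional to $Z_A(0)/Z_0(0)$. For $e=(v,v')$ and $s=\one_{v'}-\one_v$, Proposition \ref{pr:para} gives
\[
\frac{\partial}{\partial J_e}\log\frac{Z_A(0)}{Z_0(0)}=\frac{e^{A_e}G_A(s)+e^{-A_e}G_A(-s)}2-G_0(s)\ge0 ,
\]
so this density is increasing in $r$. By Ginibre's inequality \cite{Gi70}, any two functions $\cos(s\cdot\theta)$ and $\cos(s'\cdot\theta)$ have non negative covariance when $A=0$. Hence $G_0$ is increasing in $r$, and the logarithm of the density of $\PP_N^0$ has non negative mixed second derivatives. Under the latter condition increasing functions are positively correlated (the FKG inequality, see \cite{KR80}). Therefore $\EE_N[r_xr_yG_0]\ge\EE_N^0[r_xr_yG_0]$, and \eqref{eq:reduction} applies.
\end{proof}

Thus any lower bound for the two-point function of the neutral theory holds at every density, whatever the lattice spacing and the mass counterterm. For $m^2>0$ the neutral theory is disordered, and the condensate has to come from the law of the modulus in \eqref{eq:reduction}.

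\subsection{A lower bound by random paths}

\begin{proposition}\label{pr:paths}
Let $\mathsf p$ be a probability measure on the self-avoiding paths from $x$ to $y$ in a finite graph. Then
\[
G_0(\one_x-\one_y)\ge\Big[\sum_{\gamma,\gamma'}\mathsf p(\gamma)\mathsf p(\gamma')\prod_{e\in\gamma\cap\gamma'}\Big(1+\frac2{J_e}\Big)\Big]^{-1},
\]
where $\gamma\cap\gamma'$ is the set of directed edges used by both paths.
\end{proposition}
\begin{proof}
Let $w_e(k)\doteq(J_e/2)^k/k!$ for $k\ge0$ and $w_e(k)\doteq0$ for $k<0$, and let $w(n)\doteq\prod_ew_e(n_e)$. A path is a current with $\partial\gamma=s\doteq\one_x-\one_y$. Put $\tilde w(n)\doteq\sum_\gamma\mathsf p(\gamma)w(n-\gamma)$. By \eqref{eq:flux} the sum of $\tilde w$ over the currents with $\partial n=s$ is $Z_0(0)$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:cs}
Z_0(0)^2\le Z_0(s)\sum_{\gamma,\gamma'}\mathsf p(\gamma)\mathsf p(\gamma')\sum_{\partial n=s}\frac{w(n-\gamma)w(n-\gamma')}{w(n)} .
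\end{equation}
On an edge used by at most one of the two paths, the last quotient has the same factor as $w(n-\gamma-\gamma')$. On a common edge we use
\[
\frac{w_e(k-1)^2}{w_e(k)}=w_e(k-2)+\frac2{J_e}\,w_e(k-1),\qquad k\ge0 .
\]
The inner sum in \eqref{eq:cs} is therefore equal to
\[
\sum_{S\subset\gamma\cap\gamma'}Z_0(-s+\partial S)\prod_{e\in S}\frac2{J_e}.
\]
Since $Z_0(\,\cdot\,)\le Z_0(0)$, this is at most $Z_0(0)\prod_{e\in\gamma\cap\gamma'}(1+2/J_e)$.
\end{proof}

\section{The massive field at finite density}\label{se:density}

We first exclude condensation for $\mu<m$. For $\mu>m$ we then show that the modulus is close to $\sqrt W$ at a typical point, and that the region where it is small is sparse. The two inequalities of the previous section turn this information into long range order.

\subsection{Absence of a condensate below the mass}

\begin{theorem}\label{th:absence}
For $\mu<m$ and all $\la,\beta>0$,
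\[
\frac1{|\La|^2}\sum_{x,y}\om(\overline\ph_x\ph_y)\le\frac{\coth(\beta(m-\mu)/2)}{m\,|\La|}.
\]
\end{theorem}
\begin{proof}
Let $X\doteq\sum_x\ph_x$ and $g(t)\doteq Z^{-1}\Tr(e^{-(\beta-t)K}Xe^{-tK}\overline X)$ for $0\le t\le\beta$. Then $g(0)=g(\beta)$ and $g'(\beta)-g'(0)=\mathcal D(X)=2|\La|$. Since $[Q,X]=X$ and $[H,[H,X]]=m^2X+\la\sum_xr_x^2\ph_x$, on the circle of length $\beta$ we have
\[
\big(m^2-(\partial_t+\mu)^2\big)g=2|\La|\,\delta_0-\la\sum_{x,y}\int r_x(t)^2\ph_x(t)\overline\ph_y(0)\,d\nu .
\]
The last integrals are non negative by Section \ref{se:integral}. For $\mu<m$ the operator on the left has the positive Green function $\frac1{2m}\sum_{k\in\ZZ}e^{-\mu(t+k\beta)-m|t+k\beta|}$. Hence $g(0)\le\frac{|\La|}m\sum_ke^{-(m-\mu)\beta|k|}$, which is the claim.
\end{proof}

\subsection{The amplitude of the field}

From now on we fix $m$ and $\sigma_0>0$, and we assume
\[
\sigma\ge\sigma_0,\qquad W=\sigma/\la\ge1+T .
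\]
In the rest of this section constants depend only on $d$, $m$ and $\sigma_0$. We write $o(1)$ for a quantity which tends to zero as $(1+T)/W\to0$, uniformly in $L$, in $\sigma\ge\sigma_0$ and in the sites involved.

\begin{proposition}\label{pr:amplitude}
We have $\om\big((r_x^2/W-1)^2\big)=o(1)$ and $\om(|\Pi_x|^2)=\sigma W\,o(1)$.
\end{proposition}
\begin{proof}
Consider the non negative operator
\[
\tilde K\doteq K+\frac{\sigma W}4|\La|=\frac12\sum_x|\Pi_x|^2+\frac12\sum_{\langle xy\rangle}|\ph_x-\ph_y|^2+\frac\la4\sum_x(r_x^2-W)^2
\]
and let $\tilde Z(\beta)\doteq\Tr e^{-\beta\tilde K}$. Dropping the gradient term in \eqref{eq:dia} gives
\[
\tilde Z(\beta/2)\le\big(CT^{3/2}(W/\sigma)^{1/2}\big)^{|\La|}.
\]
For a lower bound take the coherent states of unit width centred at positions $z_x$ and momenta $p_x$. If $|z_x-\sqrt W|^2\le T/\sigma$ for all $x$, the expectation value of $\tilde K$ is at most $\frac12\sum_x|p_x-\mu z_x^\perp|^2+C(\sigma+T)|\La|$. Here we used $\mu^2\le C\sigma$, $\la\le\sigma$ and $T\le W$. The resolution of the identity and Jensen's inequality yield
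\[
\tilde Z(\beta)\ge\Big(\frac{T^2}{2\sigma}\,e^{-C(1+\beta\sigma)}\Big)^{|\La|}.
\]
By convexity of $\log\tilde Z$,
\[
\frac{\om(\tilde K)}{|\La|}\le\frac{2T}{|\La|}\log\frac{\tilde Z(\beta/2)}{\tilde Z(\beta)}\le C(\sigma+T)+T\log\frac{\sigma W}T=\sigma W\,o(1).
\]
Both claims follow from translation invariance and $\la W^2=\sigma W$.
\end{proof}

\subsection{Stability under local changes of the mass}

Proposition \ref{pr:amplitude} does not exclude thin walls, far apart from each other, on which the field vanishes. To rule them out we need a lower bound which holds at every site and survives an arbitrary inhomogeneous increase of the mass.

\begin{proposition}\label{pr:stability}
There is $c_1>0$ with the following property. Let $W\ge(1+T)/c_1$ and $0\le\zeta_x\le\sigma/2$ for all $x$. Then the Gibbs state of $K+\frac12\sum_x\zeta_xr_x^2$ satisfies $\om(r_x^2)\ge c_1W$ at every site.
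\end{proposition}
\begin{proof}
In this proof $H$, $K$, $V$ and $\om$ include the perturbation. We write $m_x^2\doteq m^2+\zeta_x$ and $u(x)\doteq\om(r_x^2)$.

{\it Step 1. The field is large somewhere near every site.}
The components of $\pi_x+\mu\ph_x^\perp$ commute with those of all the $\Pi_y$. We apply \eqref{eq:D} to the two components of $\sum_x\psi_x(\pi_x+\mu\ph_x^\perp)$, with $\psi$ real, and add the results. Only the Hessian of $V$ contributes, and we find
\[
\sum_{\langle xy\rangle}(\psi_x-\psi_y)^2\ge\sum_x\psi_x^2\big(\sigma-\zeta_x-2\la u(x)\big)\ge\sum_x\psi_x^2\Big(\frac\sigma2-2\la u(x)\Big).
\]
Let $\psi$ be the indicator of a cube of side $\ell=\lceil8d/\sigma\rceil$, or of $\La$ if $L\le\ell$. The left hand side is then at most $\frac\sigma4\sum_x\psi_x^2$. So every such cube contains a site $y$ with $u(y)\ge W/8$. If $\sigma\ge8d$ then $\ell=1$ and we are done. Henceforth $\sigma<8d$, so that $\mu$, $m_x$ and $\ell$ are bounded and $\sigma_0\le\la W\le8d$.

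{\it Step 2. The momenta.}
We use an inequality of Falk-Bruch type, cf. \cite{DLS78}. Let $O=\Pi_{x,1}=i[K,\ph_{x,1}]$, and let $l_{ij}$ be the logarithmic mean of $\rho_i$ and $\rho_j$, equal to $T(\rho_i-\rho_j)/(E_j-E_i)$ if $E_i\neq E_j$. Then $\sum l_{ij}|O_{ji}|^2=T\,\mathcal D(\ph_{x,1})=T$. Furthermore
\[
\frac{\rho_i+\rho_j}2\le l_{ij}+\frac{|\rho_i-\rho_j|}2,\qquad(\rho_i-\rho_j)^2=\beta\,l_{ij}(\rho_i-\rho_j)(E_j-E_i).
\]
The Cauchy-Schwarz inequality gives $\om(O^2)\le T+\frac12\mathcal D(O)^{1/2}$. From $[\Pi_{x,1},\Pi_{x,2}]=2i\mu$ we get
\[
\mathcal D(O)=4\mu^2+\om(\partial^2V/\partial\ph_{x,1}^2)\le4\mu^2+2d+3\la u(x).
\]
The same holds for $\Pi_{x,2}$. Since $\pi_x=\Pi_x+\mu\ph_x^\perp$, we conclude that
\begin{equation}\label{eq:pi}
\om(|\pi_x|^2)\le CWa_x,\qquad a_x\doteq\frac{1+T+u(x)}W .
\end{equation}

{\it Step 3. The fourth moments.}
The operator $\ph_y\cdot\pi_x$ commutes with $Q$, so its commutator with $H$ has vanishing expectation value. This is the virial identity
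\begin{equation}\label{eq:virial}
\om(\pi_x\cdot\pi_y)+\sum_{z\sim x}\om(\ph_z\cdot\ph_y)=\om\big((m_x^2+2d+\la r_x^2)\,\ph_x\cdot\ph_y\big),
\end{equation}
where $z$ runs over the neighbours of $x$. Let $R\doteq\max_x\om(r_x^4)^{1/2}$, so that $u\le R$. For $y=x$, \eqref{eq:pi} and \eqref{eq:virial} give
\[
\la\,\om(r_x^4)\le CWa_x+2d\sqrt{u(x)R}.
\]
At a site where the maximum is attained this implies $\sigma_0R^2\le CW(W+R)$, whence $R\le CW$. Consequently, at every site,
\begin{equation}\label{eq:fourth}
a_x\le C,\qquad\om(r_x^4)\le CW^2a_x^{1/2}.
\end{equation}

{\it Step 4. Propagation to the neighbours.}
Let $y$ be a neighbour of $x$ in \eqref{eq:virial}. All the terms $\om(\ph_z\cdot\ph_y)$ are non negative by Section \ref{se:integral}, and the one with $z=y$ is $u(y)$. Using H\"older's inequality, \eqref{eq:pi} and \eqref{eq:fourth},
\[
u(y)\le CW\sqrt{a_xa_y}+\la\,\om(r_x^4)^{3/4}\om(r_y^4)^{1/4}\le CWa_x^{3/8}.
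\]
As $(1+T)/W\le a_x\le Ca_x^{3/8}$, it follows that $a_y\le Ca_x^{3/8}$. By Step 1, every $x$ is joined in at most $d\ell$ steps to a site $y$ with $a_y\ge1/8$. Iterating, we obtain $a_x\ge2c_1$ for a constant $c_1\in(0,1/8]$. If $(1+T)/W\le c_1$, this gives $u(x)\ge c_1W$.
\end{proof}

\subsection{Regions of small field}

We divide the time circle into $M\doteq\lceil\beta\rceil$ windows $I_j=[j\tau,(j+1)\tau]$, of length $\tau=\beta/M$. Notice that $1\le1/\tau\le2(1+T)$. A {\it cell} is a pair $(x,j)$ formed by a site and a window. We let $N$ run through multiples of $M$ and we put
\[
b^2\doteq c_1W/8 .
\]
The cell $(x,j)$ is called {\it bad} if $r_x(t)<b$ at some grid time $t\in I_j$, and {\it good} otherwise.

\begin{proposition}\label{pr:peierls}
Let $W\ge(1+T)/c_1$. There is $\eta=o(1)$ such that, for all sufficiently large $N$ and every set $S$ of cells,
\[
\PP_N(\text{all cells of $S$ are bad})\le\eta^{|S|}.
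\]
\end{proposition}
\begin{proof}
We work first with the continuous paths under $\PP$. A cell is {\it low} if $r_x\le2b$ throughout its window. It is {\it rough} if $r_x$ takes there both a value below $b$ and a value above $2b$. Every bad cell is low or rough.

Let $S_j$ be the set of sites $x$ with $(x,j)\in S$, and let $U_j\doteq\frac\sigma4\sum_{x\in S_j}r_x^2$. Differentiating $\log\Tr e^{-\beta(K+tU_j)}$ in $t\in[0,1]$ and applying Proposition \ref{pr:stability}, we find
\[
\Tr e^{-\beta(K+U_j)}\le Z\,e^{-\beta\sigma c_1W|S_j|/4}.
\]
By the Feynman-Kac-It\^o formula and H\"older's inequality for traces,
\[
\EE\exp\Big(-\sum_j\int_{I_j}U_j\,dt\Big)=\frac1Z\Tr\prod_je^{-\tau(K+U_j)}\le\prod_j\Big(\frac{\Tr e^{-\beta(K+U_j)}}Z\Big)^{1/M}\le e^{-2\sigma\tau b^2|S|}.
\]
If all cells of $S$ are low, then $\sum_j\int_{I_j}U_j\,dt\le\sigma\tau b^2|S|$. This event has therefore probability at most $\eta_1^{|S|}$, with $\eta_1\doteq e^{-\sigma_0\tau b^2}$.

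Next choose $\chi$ as in Proposition \ref{pr:increments}, with $\chi'=1$ on $[b,2b]$. In a rough cell the oscillation of $\chi(r_x)$ is at least $b$. Since $2\sum_{k\ge0}2^{-k/4}<13$, the window then has a dyadic subinterval, of some length $2^{-k}\tau$, over which the increment of $\chi(r_x)$ is at least $2^{-k/4}b/13$ in absolute value. Prescribe such an interval and the sign of the increment in every cell of $S$. By Proposition \ref{pr:increments} and the exponential Chebyshev inequality, the probability that all these increments occur is at most the product over the cells of $\exp(-2^{k/2}b^2/338)$. Summing over the choices, all cells of $S$ are rough with probability at most $\eta_2^{|S|}$, where
\[
\eta_2\doteq\sum_{k\ge0}2^{k+1}\exp\big(-2^{k/2}b^2/338\big).
\]

Both $\eta_1$ and $\eta_2$ are $o(1)$. If all cells of $S$ are bad, at least half of them are low or at least half are rough. The $\PP$-probability of this is at most $(\eta/2)^{|S|}$, with $\eta\doteq4\max(\eta_1,\eta_2)^{1/2}$. Finally, $\nu_N\to\nu$ in total variation and there are finitely many sets $S$, so the bound with $\eta$ holds under $\PP_N$ for large $N$.
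\end{proof}

\subsection{Construction of the condensate}

We can now prove the main result.

\begin{theorem}[Condensation]\label{th:main}
Let $d\ge2$ and $m,\sigma_0,\epsilon>0$. There are $C_\epsilon=C_\epsilon(d,m,\sigma_0)$ and $L_0=L_0(d)$ with the following property. Suppose that
\begin{equation}\label{eq:hyp}
\mu^2-m^2\ge\sigma_0,\qquad W=\frac{\mu^2-m^2}\la\ge C_\epsilon(1+T),\qquad L\ge L_0,
\end{equation}
and, if $d=2$, that $\beta\ge L$. Then for all $x,y\in\La$
\[
|\om(\overline\ph_x\ph_y)-W|\le\epsilon W,\qquad|\om(q_x)-\mu W|\le\epsilon\mu W .
\]
The same holds for the ground state, with $T=0$ in \eqref{eq:hyp}.
\end{theorem}
\begin{proof}
Since $q_x=\mu r_x^2+\ph_x^\perp\cdot\Pi_x$ and $\sigma\le\mu^2$, the statement about the charge density follows from Proposition \ref{pr:amplitude}. So do the upper bound $\om(\overline\ph_x\ph_y)\le\om(r_x^2)=(1+o(1))W$ and the case $x=y$. It remains to prove the lower bound for $x\ne y$.

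If $d\ge3$, put $D=d$ and use only the cells of the window $I_0$. If $d=2$, put $D=3$ and use the cells of $L$ consecutive windows centred at $I_0$; this is possible because $M\ge L$. In both cases we can identify these cells with the points of a cube of side $L$ in $\ZZ^D$, respecting adjacency, in such a way that $(x,0)$ and $(y,0)$ have distance at least $L/5$ from its complement. By Proposition \ref{pr:peierls}, the set of bad cells in the cube satisfies the hypothesis of Proposition \ref{pr:routes}. We obtain an event $\mathcal E$ and, for $r\in\mathcal E$, a random self-avoiding path $\Gamma$ of good cells from $(x,0)$ to $(y,0)$.

We lift $\Gamma$ to a path $\gamma$ from $x$ to $y$ in the grid. The vertices of the cell $(z,j)$ are the $(z,t)$ with $j\tau\le t<(j+1)\tau$, and its temporal edges are the $\tau/\delta$ edges over $z$ contained in $I_j$. A spatial step of $\Gamma$ is made at a grid time chosen uniformly among the $\tau/\delta$ available ones, independently for different steps. A temporal step uses the single edge which joins the two cells. Within a cell, $\gamma$ runs along the time direction from the vertex of entrance to the vertex of exit. The path $\gamma$ is self-avoiding, and $r\ge b$ at all its vertices.

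Let $\gamma,\gamma'$ be independent lifts of two paths $\Gamma,\Gamma'$. We estimate the product in Proposition \ref{pr:paths}, using \eqref{eq:J} with $\delta$ so small that $\sinh\mu\delta\le2\mu\delta$. A common temporal edge belongs to a common cell and has $J_e\ge b^2/2\delta$. The temporal edges of one common cell thus contribute at most
\[
(1+4\delta/b^2)^{\tau/\delta}\le e^{4\tau/b^2}.
\]
A spatial step common to $\Gamma$ and $\Gamma'$ is made along the same edge with probability $\delta/\tau$, and that edge has $J_e\ge\delta b^2$. On average such a step contributes at most $1+2/(\tau b^2)$. The average of the product over the lifts is therefore at most $e^{\kappa|\Gamma\cap\Gamma'|}$, where $|\Gamma\cap\Gamma'|$ counts the common cells and
\[
\kappa\doteq\frac{4\tau}{b^2}+\frac2{\tau b^2}=o(1).
\]
This bound does not depend on $N$.

Let $\Xi(r)$ be the average of $e^{\kappa|\Gamma\cap\Gamma'|}$ over two independent paths. On $\mathcal E$, Proposition \ref{pr:paths} gives $G_0(\one_x-\one_y)\ge1/\Xi\ge2-\Xi$. By Proposition \ref{pr:routes}, for all large $N$,
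\[
\EE_N\big[G_0(\one_x-\one_y)\big]\ge2\PP_N(\mathcal E)-\EE_N[\one_{\mathcal E}\,\Xi]\ge1-C\big(\kappa+\eta^{3^{-D}}\big)=1-o(1).
\]
Since $0\le G_0\le1$, inequality \eqref{eq:reduction} now implies, for $0<\epsilon<1$,
\[
\om(\overline\ph_x\ph_y)\ge\Big(1-\frac\epsilon2\Big)W\Big(1-o(1)-2\,\PP\big(r_x^2<(1-\epsilon/2)W\big)\Big).
\]
The last probability is $o(1)$ by Proposition \ref{pr:amplitude}. This proves the lower bound if $C_\epsilon$ is large enough.
\end{proof}

At fixed $\la$, the hypothesis \eqref{eq:hyp} holds for all large $\mu$. A condensate thus forms at every coupling, and it persists up to temperatures of order $(\mu^2-m^2)/\la$ when $d\geq3$. At fixed $\mu>m$ and $T$, the hypothesis holds for all small $\la$, and
\[
\lim_{\la\to0}\la\,\om(\overline\ph_x\ph_y)=\mu^2-m^2,\qquad\lim_{\la\to0}\la\,\om(q_x)=\mu(\mu^2-m^2),
\]
uniformly in $x$, $y$ and $L\geq L_0$. In particular the limit $\la\to0$ may be taken after the thermodynamic limit. This is the lattice form of the Gross-Pitaevskii limit proposed in \cite[Section 3.2.1]{BFP21}. Both formulas keep their form in physical units. Since $\sigma_0$ is arbitrary, they hold for every lattice spacing $a$, and hence also in a joint limit $a\to0$, $\la\to0$ in which $\la$ decreases sufficiently fast.

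\section{Spontaneous symmetry breaking and the Goldstone mode}\label{se:ssb}

The states considered so far are $U(1)$ invariant. To select a phase we add an external field $h\in(0,1]$, and we denote by $\om_h$ the Gibbs state of
\[
K_h\doteq K-h\sum_x\ph_{x,1}.
\]
In this section $m$, $\mu$ and $\la$ are fixed. Constants may depend on them and on $\epsilon$, but not on $L$, $h$ or the temperature, which is subject to the hypotheses of Theorem \ref{th:main}.

\subsection{The one-point function}

That long range order implies symmetry breaking is a general principle, see \cite{KT93}. We give a short argument which also provides the size of the order parameter.

\begin{theorem}\label{th:ssb}
Let $0<\epsilon<1$. Under the hypotheses of Theorem \ref{th:main}, with $C_\epsilon$ enlarged if necessary,
\[
\om_h(\ph_{x,1})\ge(1-\epsilon)\sqrt W-\frac C{h|\La|}.
\]
In particular $\liminf_{h\to0}\liminf_{L\to\infty}\om_h(\ph_{x,1})\ge(1-\epsilon)\sqrt W$.
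\end{theorem}
\begin{proof}
Let $\Phi\doteq|\La|^{-1}\sum_x\ph_x$, with real part $\Phi_1$. By Theorem \ref{th:main} and Proposition \ref{pr:amplitude}, $\om(|\Phi|^2)\ge(1-o(1))W$ and $\om(|\Phi|^4)\le\om(r_x^4)\le(1+o(1))W^2$. So $|\Phi|\ge(1-\epsilon/3)\sqrt W$ with probability at least $1/2$ in the state $\om$. The law of $\Phi$ is rotation invariant. Hence $\Phi_1\ge(1-2\epsilon/3)\sqrt W$ with probability at least some $c>0$.

Choose smooth real functions $f_1,f_2$ of $\Phi_1$ with $f_1^2+f_2^2=1$, such that $f_1=0$ below $(1-\epsilon)\sqrt W$ and $f_1=1$ above $(1-2\epsilon/3)\sqrt W$. Let $\rho$ be the density matrix of $\om$, and put $p_k\doteq\om(f_k^2)$ and $\rho^{(k)}\doteq f_k\rho f_k/p_k$. Then $p_1\ge c$. We have
\[
\sum_kf_kKf_k=K+\frac12\sum_k|\nabla f_k|^2\le K+\frac C{|\La|}.
\]
The map $\rho\mapsto\sum_kf_k\rho f_k$ is unital and trace preserving, so the entropies satisfy
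\[
S(\rho)\le S\Big(\sum_kp_k\rho^{(k)}\Big)\le\sum_kp_kS(\rho^{(k)})+\log2 .
\]
Let $\mathcal F(\rho)\doteq\Tr\rho K-TS(\rho)$, and let $F_h$ be the free energy of $K_h$. We have shown that $\sum_kp_k\mathcal F(\rho^{(k)})\le F_0+C$. Since $\mathcal F(\rho^{(2)})\ge F_0$, it follows that $\mathcal F(\rho^{(1)})\le F_0+C$. The Gibbs variational principle, used twice, gives
\[
F_0-h|\La|\,\om_h(\Phi_1)\le F_h\le\mathcal F(\rho^{(1)})-h|\La|(1-\epsilon)\sqrt W .
\]
The claim follows by translation invariance.
\end{proof}

\subsection{The Goldstone mode}

For a momentum $\pp\in(-\pi,\pi]^d$ of the dual lattice let
\[
\hat q_\pp\doteq|\La|^{-1/2}\sum_xe^{i\pp x}q_x,\qquad\hat\ph_\pp\doteq|\La|^{-1/2}\sum_xe^{i\pp x}\ph_{x,2}.
\]
The spectral measure $\hat G_\pp$ of the commutator between the charge density and the transverse field is defined by
\[
i\,\om_h\big([e^{itK_h}\hat q_\pp^{\,*}e^{-itK_h},\hat\ph_\pp]\big)=\int e^{-iEt}\,\hat G_\pp(dE).
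\]
The next statement is a quantitative Goldstone Theorem, obtained by the method of \cite{Wa66}.

\begin{theorem}\label{th:goldstone}
Under the hypotheses of Theorem \ref{th:ssb},
\[
\int\hat G_\pp(dE)=\om_h(\ph_{x,1}),\qquad\int|E|\,|\hat G_\pp|(dE)\le C\sqrt{|\pp|^2+h}.
\]
\end{theorem}
\begin{proof}
The first identity is the case $t=0$ of the definition, because $i[q_x,\ph_{x,2}]=\ph_{x,1}$. In an eigenbasis of $K_h$,
\[
\hat G_\pp=i\sum_{j,k}(\rho_j-\rho_k)\,\overline{(\hat q_\pp)_{kj}}\,(\hat\ph_\pp)_{kj}\,\delta_{E_k-E_j}.
\]
By the Cauchy-Schwarz inequality and \eqref{eq:D}, applied to $K_h$, the second integral is at most $\big(\mathcal D(\hat q_\pp)\mathcal D(\hat\ph_\pp)\big)^{1/2}$. A direct computation gives $\mathcal D(\hat\ph_\pp)=1$ and
\[
\mathcal D(\hat q_\pp)=\frac1{|\La|}\sum_{\langle xy\rangle}|e^{i\pp x}-e^{i\pp y}|^2\,\om_h(\ph_x\cdot\ph_y)+h\,\om_h(\ph_{x,1})\le|\pp|^2u+h\sqrt u,
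\]
where $u\doteq\om_h(r_x^2)$. It remains to bound $u$. By the variational principle $|\La|u\le F_h-F_h'$, where $F_h'$ is the free energy of $K_h-\sum_xr_x^2$. A coherent trial state gives $F_h\le C|\La|$. The free energy decreases with the temperature, and $T\le W$. So the bound \eqref{eq:dia} for this operator, taken at temperature $W$, gives $F_h'\ge-C|\La|$.
\end{proof}

By Theorems \ref{th:ssb} and \ref{th:goldstone}, in large volumes a fixed amount of spectral weight lies at frequencies $|E|\le C'\sqrt{|\pp|^2+h}$. Moreover, for every test function $g$,
\[
\Big|\int g\,d\hat G_\pp-g(0)\,\om_h(\ph_{x,1})\Big|\le C\|g'\|_\infty\sqrt{|\pp|^2+h}.
\]
Let $L\to\infty$, then $h\to0$ and $\pp\to0$, along subsequences. Then $\hat G_\pp$ converges in the sense of distributions to $\phi\,\delta(E)$, where $\phi\ge(1-\epsilon)\sqrt W$ is the limiting one-point function. This is the relation of \cite[Theorem 4.1]{BFP21}, here for the exact lattice theory and with the breaking of the symmetry proved.

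\appendix

\section{Increments of the modulus}

Although $\nu$ is complex, the modulus fluctuates in time no more than a Brownian motion.

\begin{proposition}\label{pr:increments}
Let $\chi:[0,\infty)\to\RR$ be smooth, with $|\chi'|\le1$ and $\chi'$ compactly supported in $(0,\infty)$. For all real step functions $\xi_x$ on $[0,\beta]$,
\[
\EE\exp\Big(\sum_x\int_0^\beta\xi_x(t)\,d\chi(r_x(t))\Big)\le\exp\Big(\frac12\sum_x\int_0^\beta\xi_x(t)^2dt\Big).
\]
\end{proposition}
\begin{proof}
Divide $[0,\beta]$ into intervals of lengths $t_k$ on which all the $\xi_x$ take constant values $\xi_{x,k}$, and put $\Theta_k\doteq\sum_x\xi_{x,k}\chi(r_x)$. The left hand side equals $Z^{-1}\Tr\prod_ke^{-\Theta_k}e^{-t_kK}e^{\Theta_k}$. For $\Theta=\Theta_k$,
\[
e^{-\Theta}Ke^{\Theta}=K-\frac12|\nabla\Theta|^2-iB,\qquad B\doteq\frac12(\nabla\Theta\cdot\Pi+\Pi\cdot\nabla\Theta),
\]
and $|\nabla\Theta|^2\le\sum_x\xi_{x,k}^2$. The operator $B$ is a sum of symmetric first order operators in separate variables, with smooth compactly supported coefficients. It generates a unitary group and is infinitesimally bounded with respect to $K$. Trotter's formula gives
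\[
e^{-\Theta}e^{-tK}e^{\Theta}=\operatorname*{s-lim}_{n\to\infty}\Big(e^{-tK/n}\,e^{t|\nabla\Theta|^2/2n}\,e^{itB/n}\Big)^n .
\]
Let $\|\cdot\|_p$ be the Schatten norm with $p=\beta/t\ge1$. By H\"older's inequality the norm of the $n$-th approximant is at most
\[
\|e^{-tK/n}\|_{np}^n\,e^{t\sum_x\xi_{x,k}^2/2}=Z^{t/\beta}e^{t\sum_x\xi_{x,k}^2/2}.
\]
This bound passes to the strong limit. A second application of H\"older's inequality, with exponents $\beta/t_k$, concludes the proof.
\end{proof}

\section{Random paths avoiding the bad cells}

Distances in $\ZZ^D$ are taken in the maximum norm, and paths make nearest neighbour steps. Two points at distance one are called $*$-adjacent, and $S^+$ is the set of points within distance one of $S$. The number of $*$-connected sets of $k$ points containing a given point is at most $C^k$. We shall use the following theorem of Kesten \cite{Ke86}, see also \cite{Ti13}. If $\mathcal C$ is finite and $*$-connected, then its {\it exterior boundary}, namely the intersection of $\mathcal C^+$ with the infinite nearest neighbour component of $\ZZ^D\setminus\mathcal C$, is connected by nearest neighbour steps.

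The multiscale paths below are a variant of those of \cite{HM98}, and the detours are like those of \cite{OA26a}. No independence is assumed for the bad set.

\begin{proposition}\label{pr:routes}
For $D\ge3$ there are positive constants $c$, $C$, $L_0$ with the following property. Let $\mathcal Q\subset\ZZ^D$ be a cube of side $L\ge L_0$, and let $x\ne y$ have distance at least $L/5$ from its complement. Let $\mathcal B\subset\mathcal Q$ be a random set such that $\PP(S\subset\mathcal B)\le\eta^{|S|}$ for all $S$, with $\eta\le c$. Then there are an event $\mathcal E$ with $\PP(\mathcal E)\ge1-C\eta$ and, on $\mathcal E$, a probability measure $\mathsf p_{\mathcal B}$ on the self-avoiding paths from $x$ to $y$ in $\mathcal Q\setminus\mathcal B$, such that for $0\le\kappa\le c$
\[
\EE\Big[\one_{\mathcal E}\sum_{\Gamma,\Gamma'}\mathsf p_{\mathcal B}(\Gamma)\mathsf p_{\mathcal B}(\Gamma')\,e^{\kappa|\Gamma\cap\Gamma'|}\Big]\le1+C\big(\kappa+\eta^{3^{-D}}\big).
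\]
Here $|\Gamma\cap\Gamma'|$ is the number of common points.
\end{proposition}
\begin{proof}
{\it Step 1. Paths which rarely come close.}
Let $n\doteq\dist(x,y)$, and suppose that this distance is attained in the first coordinate. With $w(t)\doteq\max(1-|t|,0)$ define, for $t=0,\dots,n$,
\[
X(t)\doteq x+\frac tn(y-x)+(0,Y(t)),\qquad Y(t)\doteq\sum_{j\ge0}\sum_k2^{3j/4}\,U_{j,k}\,w(2^{-j}t-k).
\]
The sum extends over the pairs with $[(k-1)2^j,(k+1)2^j]\subset[0,n]$. The $U_{j,k}$ are uniform in $[-1,1]^{D-1}$, independent of each other and of $\mathcal B$. Then $Y(0)=Y(n)=0$ and $|Y|\le3n^{3/4}$, and $Y$ has Lipschitz constant at most $2\sum_j2^{-j/4}$. Let $\gamma$ be obtained by rounding the $X(t)$ to lattice points and joining successive ones by shortest paths. For $L_0$ large, $\gamma$ stays at distance greater than $L/10+1$ from the complement of $\mathcal Q$.

Let $X'$, $Y'$, $\gamma'$ be an independent copy. Comparing first coordinates gives $|t-t'|\le|X(t)-X'(t')|$. By the Lipschitz bound it follows that $|Y(t)-Y'(t)|\le C|X(t)-X'(t')|$ for all $t,t'$. Hence, for some $c_2>0$,
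\[
\mathcal I\doteq\sum_{z\in\gamma}e^{-\dist(z,\gamma')}\le C\sum_{t=0}^ng_t,\qquad g_t\doteq e^{-c_2|Y(t)-Y'(t)|}.
\]
Let $0\le s<t\le n$ and suppose $\ell\doteq\min(t-s,n-t)\ge2$. Choose $j$ with $2^{j+1}\le\ell<2^{j+2}$, and let $k$ be an integer nearest to $2^{-j}t$. The term with indices $(j,k)$ is supported in $(s,n)$, and the coefficient of $U_{j,k}$ in $Y(t)$ is at least $2^{3j/4}/2$. Given all the other variables, $Y(t)$ therefore has a density bounded by $2^{-3j(D-1)/4}\le8\ell^{-3/2}$. Let $\mathcal A_s$ be the $\sigma$-algebra generated by $Y$ and $Y'$ up to time $s$. We obtain $\EE[g_t\mid\mathcal A_s]\le C\ell^{-3/2}$, and thus
\[
\EE\Big[\sum_{t\ge s}g_t\Bigm|\mathcal A_s\Big]\le C_2
\]
for all $s$ and $n$. Ordering the times and conditioning successively gives $\EE(\sum_tg_t)^k\le k!\,C_2^k$ for all $k$. Consequently, for all sufficiently small $\alpha\ge0$,
\begin{equation}\label{eq:eit}
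\EE\,e^{\alpha\mathcal I}\le1+C\alpha .
\end{equation}

{\it Step 2. Detours.}
Let $\mathcal E$ be the event that every $*$-component $\mathcal C$ of $\mathcal B$ has fewer than $L/10$ points and leaves both $x$ and $y$ in the infinite component of $\ZZ^D\setminus\mathcal C$. A component of $k$ points which contains $x$, or separates it from infinity, has a point within distance $k$ of $x$. Hence, for small $\eta$,
\[
\PP(\mathcal E^c)\le L^D(C\eta)^{L/10}+2\sum_{k\ge1}(2k+1)^D(C\eta)^k\le C'\eta .
\]
On $\mathcal E$ we modify $\gamma$ by a fixed rule. Suppose that the path meets a component $\mathcal C$. The point before its first visit to $\mathcal C$ and the point after its last visit belong to the exterior boundary of $\mathcal C$. We replace the piece between them by a path in this boundary, which contains no point of $\mathcal B$. We repeat this until no component is met, and then erase the loops. The resulting path $\Gamma$ is contained in the union of $\gamma$ and of the sets $\mathcal C^+$ with $\mathcal C\cap\gamma\ne\emptyset$. In particular it lies in $\mathcal Q\setminus\mathcal B$. Its law given $\mathcal B$ is $\mathsf p_{\mathcal B}$.

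{\it Step 3. Intersections after the detours.}
Fix $\gamma$ and $\gamma'$. A point of $\Gamma\cap\Gamma'$ lies either in $\gamma\cap\gamma'$ or in a $*$-component of $\mathcal B^+$ which meets both $\gamma$ and $\gamma'$. Let $\Omega$ run over the finite $*$-connected sets which meet both. On $\mathcal E$, for $\kappa\le1$,
\[
e^{\kappa|\Gamma\cap\Gamma'|}\le e^{\kappa\mathcal I}\prod_\Omega\Big(1+e^{|\Omega|}\,\one\{\Omega\text{ is a component of }\mathcal B^+\}\Big).
\]
When the product is expanded, only families of disjoint sets contribute. A component $\Omega$ of $\mathcal B^+$ contains at least $3^{-D}|\Omega|$ points of $\mathcal B$. With $\eta'\doteq\eta^{3^{-D}}$, the probability that all members of a disjoint family are components is thus at most $\prod(2\eta')^{|\Omega|}$. A set $\Omega$ which contains $z$ and meets $\gamma'$ has more than $\dist(z,\gamma')$ points. For small $\eta$, the expectation of the product over $\mathcal B$ is therefore at most
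\[
\exp\Big(\sum_\Omega(2e\eta')^{|\Omega|}\Big)\le\exp\Big(\sum_{z\in\gamma}\ \sum_{k>\dist(z,\gamma')}(C\eta')^k\Big)\le e^{C'\eta'\mathcal I}.
\]
Averaging over $\gamma$ and $\gamma'$ and applying \eqref{eq:eit} with $\alpha=\kappa+C'\eta'$ concludes the proof.
\end{proof}

\end{document}
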